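\documentclass{article}
\usepackage{amsmath,amssymb,latexsym,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\scri}{\mathcal{I}}
\newcommand{\gh}{\hat g}
\newcommand{\ut}{\tilde u}
\newcommand{\ub}{\bar u}
\begin{document}
\title{Vacuum gravitational collapse\\ with a geodesically complete past}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth solutions of the Einstein vacuum equations, arising from complete asymptotically flat data on $\mathbb R^3$, which are past causally geodesically complete and collapse to a black hole. Their past null infinity is a smooth cone with a regular vertex. At late times the exterior is exactly Schwarzschild, or very slowly rotating Kerr, with prescribed parameters. This removes both the matter and the symmetry from Dafermos's construction of black holes with a complete regular past.
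\end{abstract}

\section{Introduction}

A spacetime is a convincing model for the formation of a black hole only if its past is free of singularities. The existence of one regular Cauchy hypersurface does not ensure this, and the natural requirement is past causal geodesic completeness. Dafermos~\cite{D} constructed asymptotically flat black hole spacetimes with this property for the self-gravitating scalar field. Examples with collisionless matter were later given by Andr\'easson~\cite{A} and, in the charged case, by Kehle and Unger~\cite{KU2}. All of these are spherically symmetric, so by Birkhoff's theorem they cannot do without matter.

In vacuum, Christodoulou~\cite{C} showed that a short pulse of radiation from past null infinity can create a trapped surface. The region he constructs contains no complete asymptotically flat Cauchy hypersurface. Cauchy data leading to trapped surfaces were found by Li and Yu~\cite{LY}; see also Chen and Klainerman~\cite{CK}. Li and Mei~\cite{LM} obtained developments with an exactly Kerr exterior. In finite regularity, Kehle and Unger~\cite{KU} prescribed the parameters of a very slowly rotating final state, and Czimek~\cite{Cz} reached extremal Kerr. To our knowledge, past completeness has not been proved for any of these developments. Li and Mei expect it for theirs and describe the further estimates that would be needed, but do not carry them out. The difficulty is that the pulse is large, and that the gluing which fixes the future also changes the past.

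Our result is the following.

\begin{theorem}\label{main}
There is an $a_0>0$ such that, for every $M>0$ and $|a|\le a_0M$, there are smooth complete vacuum Cauchy data on $\Sigma\cong\mathbb R^3$, equal outside a compact set to a Boyer--Lindquist slice of the Kerr solution with parameters $(M,a)$, whose maximal development $(\mathcal M,g)$ has these properties.
\begin{enumerate}
\item It is past causally geodesically complete. It has a smooth past null infinity $\scri^-$ with a regular vertex $i^-$, and $\mathcal M\subset J^+(\scri^-)$, so there is no white hole.
\item It has a complete future null infinity $\scri^+$ and a black hole $\mathcal B=\mathcal M\setminus J^-(\scri^+)$ containing closed trapped surfaces. To the future of $\Sigma$, the exterior and a neighbourhood of the event horizon are isometric to the corresponding part of Kerr with parameters $(M,a)$.
\item The set $\mathcal B\cap J^-(\Sigma)$ has compact closure. In particular, some Cauchy hypersurfaces do not meet $\mathcal B$.
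\item If $a=0$, then at late advanced times the solution is isometric to Schwarzschild all the way to the spacelike singularity $r=0$.
\end{enumerate}
\end{theorem}

These properties persist under small perturbations of the data supported in an inner ball, with no symmetry assumed. For $a=0$ the solutions may be pictured as follows.
\[
\begin{tikzpicture}[scale=0.8]
\fill[gray!25] (3,3)--(3.5,3.5)--(1,6)--(0.5,5.5)--cycle;
\draw (0,0)--(0,5.4);
\draw[dashed] (0,0)--(5,5)--(3,7);
\draw (0,4)--(3,7);
\draw[line width=2pt] (3.5,3.5)--(1,6);
\draw[thick] (0,5.4)--(0.8,5.4)--(1.3,5.7)--(5,5);
\draw (0.8,5.4)--(3.4,3.4);
\draw[dotted] (1.3,5.7)--(2.6,7);
\draw[very thick,densely dotted] (2.6,7)--(3,7);
\node[below] at (0,0) {$i^-$};
\node[right] at (5,5) {$i^0$};
\node[right] at (3,7.1) {$i^+$};
\node[above] at (2.4,7) {\small $r=0$};
\node at (2.3,1.6) {$\scri^-$};
\node at (4.5,6.2) {$\scri^+$};
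\node at (3.3,5.65) {$\Sigma$};
\node at (3.6,4.6) {\small Kerr};
\node at (3.85,3.3) {$A$};
\node at (3.25,2.8) {$B$};
\node at (1.75,4.35) {\small $H$};
\node at (1,2.6) {$\Gamma$};
\end{tikzpicture}
\]

The spacetime is built backwards in time, by attaching three regions to a piece of Kerr. The thin region $A$ carries a short pulse, which removes all but a small amount $m$ of the mass. The shaded region $B$ has fixed width and is close to Schwarzschild of mass $m$. Both extend from inside the black hole to $\scri^-$. We then take a hyperboloidal hypersurface $H$ in $B$ and fill in its interior with small data. Its past development $\Gamma$ is given by Friedrich's stability theorem~\cite{F}.

The new step is the control of $A$ and $B$ up to and including null infinity. Suppose the pulse has width $\eps^2$. After a conformal compactification, a boost, and a magnification of angles by $\eps^{-1}$, the problem in $A$ becomes a \emph{small} perturbation of a flat solution of the conformal field equations on a compact set. Its solution is therefore a smooth function of $\eps$, including at $\eps=0$. Undoing the boost multiplies transversal derivatives by large negative powers of $\eps$. Behind the pulse, however, ordinary differential equations show that these derivatives stay bounded at every finite radius. Hence certain Taylor coefficients in $\eps$ vanish there, and by continuity they vanish at infinity too. No weighted energy estimates are needed.

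Several ideas are borrowed. The pulse is Christodoulou's, and the requirement that its energy be isotropic is from~\cite{LY}. Rescaled descriptions of short pulses appear in Klainerman--Rodnianski~\cite{KR}, in Reiterer--Trubowitz~\cite{RT}, who use a symmetric hyperbolic system with a small parameter, and in Carruth~\cite{Ca}. Firing the pulse backwards, and removing a small residual mass by obstruction-free gluing~\cite{CR,MOT}, is the scheme of~\cite{KU}. The use of Friedrich's theorem together with an explicit exterior goes back to~\cite{CW,CD}.

Section 2 sets up the equations. Section 3 solves the problems $A$ and $B$, and Section 4 completes the proof. \emph{From now on the direction of time is reversed.} Thus we shall construct a white hole which radiates away its mass and has a complete future.

\section{The vacuum equations in a rescaled null gauge}

Let $\gamma$ be the unit round metric on $S^2$. A \emph{triple} on an interval $I$ consists of a function $f$, a vector field $b$ and a Riemannian metric $q$ on $S^2$, depending smoothly on $(u,x)\in I\times[0,1]$, such that
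\begin{equation}\label{gauge}
f=\partial_xf=0,\qquad b=0\qquad\text{on }x=1.
\end{equation}
Given $\kappa\neq0$, it defines the metrics
\begin{equation}\label{metric}
\gh=-f\,du^2+2\,du\,dx+q_{AB}(\kappa^{-1}d\theta^A+b^Adu)(\kappa^{-1}d\theta^B+b^Bdu)
\end{equation}
and $g=x^{-2}\gh$. We call the triple a \emph{solution of scale $\kappa$} if $g$ is Ricci flat for $x>0$ and the Weyl tensor of $\gh$ vanishes on $x=0$. We put
\[
r=1/x,\qquad F=r^2f,\qquad h=r^2q.
\]

The level sets of $u$ are outgoing null hypersurfaces with affine parameter $r$. The set $x=1$ is an incoming null hypersurface with affine parameter $u$. These are Gaussian null coordinates, and they exist near any null hypersurface with affinely parametrized spherical sections. Null infinity is $x=0$.

If $(f,b,q)$ is a solution of scale $1$ and $u=\eps^2\ut$, then
\begin{equation}\label{scaling}
(\tilde f,\tilde b,\tilde q)(\ut)=(\eps^2f,\,\eps b,\,q)(\eps^2\ut)
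\end{equation}
is a solution of scale $\eps$, with metric $\eps^{-2}g$, and conversely. The \emph{flat triple} of scale $\kappa$ is
\[
f=0,\qquad b=0,\qquad q=(1-\tfrac12\kappa^2ux)^2\gamma .
\]
It represents Minkowski space if $\kappa\ne0$, and it makes sense also for $\kappa=0$.

Define $\chi=\frac12\partial_rh$, and define $\zeta$ and $\chib$ by
\begin{equation}\label{defs}
\partial_rb=2\zeta^\sharp,\qquad \partial_uh=2\chib+\kappa\mathcal L_bh+F\chi .
\end{equation}
Operations on the spheres refer to $h$, with connection $\nabla$ and Gauss curvature $K$. The vacuum equations imply
\begin{align}
\partial_r\zeta+\tr\chi\,\zeta&=\kappa(\dv\chi-d\,\tr\chi),\label{zeta}\\
\partial_r\chib_{AB}&=\chi_{(A}{}^C\chib_{B)C}-\kappa\nabla_{(A}\zeta_{B)}+\zeta_A\zeta_B+\tfrac12\Pi\,h_{AB},\label{chib}\\
\partial_r^2F&=2\Pi+6|\zeta|^2,\label{F}
\end{align}
where $\Pi=-\kappa^2K+\chi\cdot\chib-\tr\chi\,\tr\chib$. On $x=1$ we have $\chib=\frac12\partial_uh$ and
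\begin{align}
\partial_u\tr\chib+|\chib|^2&=0,\label{ray}\\
\partial_u\zeta+\tr\chib\,\zeta&=-\kappa(\dv\chib-d\,\tr\chib).\label{zetau}
\end{align}
For $\kappa=1$ these are the standard null structure equations for the null pair $\partial_r$, $\partial_u-b-\frac12F\partial_r$, with curvature eliminated by the Gauss and Codazzi equations. The general case follows on replacing $(h,b)$ by $(\kappa^{-2}h,\kappa b)$. The flat triple satisfies them for every $\kappa$.

\begin{proposition}\label{jets}
Consider a vacuum metric in the above gauge.
\begin{enumerate}
\item[(i)] On $\{u=u_0,\ x>0\}$, all $u$-derivatives of $(F,b,h)$ are determined by $h$ on this set and by the $u$-derivatives of $h$ and $\zeta$ on its boundary sphere $x=1$.
\item[(ii)] On $\{x=1\}$, all $r$-derivatives of $(F,b,h)$ are determined by $h$ on this set and by $\zeta$ and the $r$-derivatives of $h$ on its sphere $u=0$.
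\end{enumerate}
In each case they are computed by a procedure which is defined for all real $\kappa$ and commutes with rotations. Its output is smooth in $\kappa$, and in any parameter in which its input is smooth.
\end{proposition}

\noindent\emph{Proof.} (i) Suppose we know $\partial_u^ih$ for $i\le j$ and $\partial_u^i(\zeta,b,\chib,F)$ for $i<j$. Apply $\partial_u^j$ to \eqref{zeta}, to the first equation of \eqref{defs}, to \eqref{chib} and to \eqref{F}, in this order. We get linear ordinary differential equations in $r$, with known coefficients, for $\partial_u^j\zeta$, $\partial_u^jb$, $\partial_u^j\chib$ and $\partial_u^jF$. Their initial values at $r=1$ come from the input and \eqref{gauge}. The second equation of \eqref{defs} then gives $\partial_u^{j+1}h$.

(ii) We know $\chib$, and \eqref{zetau} gives $\zeta$. Suppose we know $\partial_r^i(h,\zeta,\chib)$ for $i\le j$ and $\partial_r^i(b,F)$ for $i\le j+1$, as is the case for $j=0$. Apply $\partial_r^{j+1}$ to the second equation of \eqref{defs}, and substitute $\partial_r^j$ of \eqref{chib} for $\partial_r^{j+1}\chib$. Since $b$ and $F$ vanish on $x=1$, the result is a linear ordinary differential equation in $u$ for $\partial_r^j\chi$, with known coefficients. This gives $\partial_r^{j+1}h$. Then \eqref{zeta}, \eqref{chib}, \eqref{F} and \eqref{defs} give $\partial_r^{j+1}(\zeta,\chib)$ and $\partial_r^{j+2}(F,b)$.

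Only algebraic operations, differentiations and linear ordinary differential equations have been used, and $\kappa$ enters polynomially. The last assertions follow. $\Box$

\medskip
To reach $x=0$ we use Friedrich's \emph{conformal field equations}, in the form~\cite[(2.5)--(2.10)]{P} with zero cosmological constant. Their unknown is $U=(\gh,\Theta,s,L,d)$. Here $\Theta$ is the conformal factor, $L$ is the Schouten tensor of $\gh$, $\Theta d$ is its Weyl tensor, and $s=\frac14\Box\Theta+\frac1{24}\mathrm{Scal}(\gh)\Theta$. The equations are regular at $\Theta=0$. Where $\Theta>0$ they are equivalent to $\mathrm{Ric}(\Theta^{-2}\gh)=0$. Among them are
\begin{equation}\label{hess}
\hat\nabla^2\Theta=-\Theta L+s\gh,\qquad \gh^{-1}(d\Theta,d\Theta)=2\Theta s .
\end{equation}

Fix a metric $\gh^\circ$. As gauge conditions, require that the identity be a wave map from $\gh$ to $\gh^\circ$ and that $\mathrm{Scal}(\gh)=\mathrm{Scal}(\gh^\circ)$. Paetz~\cite[(3.11)--(3.15)]{P} derives from the conformal field equations and these conditions a reduced system, which has the form
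\begin{equation}\label{reduced}
\mathcal P(U):=\gh^{\alpha\beta}D_\alpha D_\beta U-\mathcal Q(U,DU)=0 .
\end{equation}
Here $D$ is the Levi-Civita connection of any fixed metric. The term $\mathcal Q$ is a universal sum of contractions of $U$, $DU$ and $\gh^{-1}$ with $\gh^\circ$, its inverse, the curvature of $D$, and their $D$-derivatives. We need the following special case of~\cite[Theorem 3.7]{P}.

\begin{quoted}\label{paetz}
Let $S$ consist of two transversally intersecting null hypersurfaces. Let $U$ be a smooth solution of \eqref{reduced} on a region which is a future development of $S$. If the conformal field equations and the gauge conditions hold to infinite order on $S$, then they hold in the whole region.
\end{quoted}

We also use Luk's existence theorem~\cite{L}. Prescribe smooth metrics on the affine sections of two such hypersurfaces, agreeing on the common sphere and satisfying Raychaudhuri's equation, and prescribe the torsion of that sphere. Then there is a smooth vacuum solution with these data in a future neighbourhood of any compact portions of the two hypersurfaces.

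\section{The characteristic initial value problems $A$ and $B$}

Let $\lambda=(\eps,a,m)$ range over a small cube $\Lambda$ centred at $0\in\mathbb R^3$, which we shrink when necessary. A single proposition will solve both problems.

\begin{proposition}\label{ext}
Let either $\kappa=\eps$ or $\kappa\equiv1$. Assume the following.
\begin{enumerate}
\item For each $\lambda$ with $\eps\ne0$ we are given a solution of scale $\kappa$ on some interval $[-\eta_\lambda,0]$. For every $j\ge0$, the jet $\partial_u^j(f,b,q)|_{u=0}$ extends to a smooth function on $\Lambda\times[0,1]\times S^2$.
\item We are given metrics $\mathring h_\lambda(u)$ on $S^2$, $0\le u\le\frac74$, which are smooth in $(\lambda,u,\theta)$ and satisfy \eqref{ray}. For $\eps\ne0$ they continue $h|_{x=1}$ smoothly across $u=0$.
\item At $\lambda=0$ these data, that is, the jets and $\mathring h$, are those of the flat triple.
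\end{enumerate}
Then there is a family of triples on $[0,\frac32]$, smooth in $\lambda\in\Lambda$, with $h|_{x=1}=\mathring h$, which for $\eps\neq0$ are solutions of scale $\kappa$ continuing the given ones smoothly. At any $\lambda$ for which the data are flat, or rotationally invariant, so is the triple.
\end{proposition}

\noindent\emph{Proof.} We follow Rendall's method~\cite{R} of correcting a formal solution, keeping track of the parameters. Let $S$ be the union of the faces $u=0$ and $x=1$ of $[0,\frac74]\times[0,1]\times S^2$.

\smallskip
\emph{Step 1: an approximate solution.} Let $\eps\neq0$. Luk's theorem gives a vacuum solution near the face $x=1$, with the data $\mathring h$ there and the given data on $u=0$. Put it in the gauge \eqref{gauge}, \eqref{metric}. By Proposition~\ref{jets}(i) and \eqref{zetau}, its jets on $u=0$ near the corner are the given ones. By Proposition~\ref{jets}(ii), its jets on $x=1$ extend smoothly to all $\lambda\in\Lambda$. We thus have compatible jets on the two faces of $S$, smooth in $\lambda$.

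Subtract the jets of the flat triple and apply Borel's lemma, first in $u$ and then, to the remainder, in $1-x$. The cutoffs depend only on $u$ and $x$, and are chosen uniformly in $\lambda$. Extend the sum to $(u,x)\in\mathbb R^2$ with compact support, using Seeley's linear extension operator~\cite{S} in each variable. Add back the flat triple, with the factor $1-\frac12\kappa^2ux$ modified away from $[0,\frac74]\times[-4,1]$ so as to be everywhere positive. We obtain a metric $\gh^\circ$ of the form \eqref{metric} on $\mathbb R^2\times S^2$, satisfying \eqref{gauge}. For $\eps\ne0$, the metric $x^{-2}\gh^\circ$ is Ricci flat to infinite order on $S\cap\{x>0\}$.

From now on, tensors are described by their components in the frames $(\partial_u,\partial_x,\kappa e_1,\kappa e_2)$, where $e_1,e_2$ are orthonormal for $\gamma$. They thereby become sections of bundles that do not depend on $\kappa$. Let $D$ be the Levi-Civita connection of $2\,du\,dx+\kappa^{-2}\gamma$. On components it acts as $(\partial_u,\partial_x,\kappa\nabla^\gamma)$, and its curvature components are constant multiples of $\kappa^2$. Hence the components of $\gh^\circ$ and of its curvature, and the coefficients of \eqref{reduced}, are smooth in $\lambda$, \emph{also where $\kappa=0$}.

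Let $W$ be the Weyl tensor of $\gh^\circ$. Let $\varphi(x)$ be a cutoff equal to $1$ near $0$ and to $0$ for $x\geq\frac12$. Define $U^\circ$ by taking $\Theta^\circ=x$, computing $s^\circ$ and $L^\circ$ from $\gh^\circ$, and setting
\[
d^\circ=x^{-1}\bigl(W-\varphi\,W|_{x=0}\bigr).
\]
This is smooth. By the first assumption, $W|_{x=0}$ vanishes to infinite order at $u=0$. So $U^\circ$ satisfies the conformal field equations to infinite order on $S$, and it satisfies the gauge conditions identically. The error $E=\mathcal P(U^\circ)$ therefore vanishes to infinite order on $S$. This holds first for $\eps\ne0$ and $x>0$, and then in general by continuity. If the data are flat, then $E=0$ on $[0,\frac74]\times[-4,1]\times S^2$.

\smallskip
\emph{Step 2: an exact solution of the reduced system.} Set
\[
\tilde E=\varphi_1(x/u)\,\varphi_2(u)\,E\quad\text{on }\{u>0,\ x<1\},\qquad \tilde E=0\quad\text{elsewhere}.
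\]
Here $\varphi_1=1$ on $[-1,\infty)$ and $\varphi_1=0$ on $(-\infty,-2]$, while $\varphi_2=1$ for $u\le\frac85$ and $\varphi_2=0$ for $u\ge\frac{17}{10}$. Since $E$ vanishes to infinite order on $S$, the function $\tilde E$ is smooth. It has compact support, and it is zero if the data are flat.

Put $t=u-x$ and $z=u+x$, and consider
\begin{equation}\label{V}
\mathcal P(U^\circ+V)=E-\tilde E,\qquad V=\partial_tV=0\ \text{ at }t=-2 .
\end{equation}
Let $i,j$ run over $z$ and the two angular directions. With $V_t=\partial_tV$ and $V_i=D_iV$, equation \eqref{V} is equivalent to
\begin{gather*}
\partial_tV=V_t,\qquad \gh^{ij}(\partial_tV_j-D_jV_t)=0,\\
-\gh^{tt}\partial_tV_t-2\gh^{ti}D_iV_t-\gh^{ij}D_iV_j=G(\lambda,t,z,\theta,V,V_t,V_i),
\end{gather*}
with $G$ smooth. For small $\lambda$ and $V$, both $-\gh^{tt}$ and $(\gh^{ij})$ are positive. So this system is symmetric hyperbolic, whether or not $\kappa$ vanishes: $\kappa$ merely multiplies the angular derivatives. By finite speed of propagation only a compact set is involved, and at $\lambda=0$ the solution is $V=0$.

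By the standard theory of such systems~\cite{K}, for small $\lambda$ there is a smooth solution on $-2\le t\le3$. It is smooth in $\lambda$, as one sees by regarding $\lambda$ as additional space variables in which nothing propagates.

The set $\{u<0\}\cup\{x>1\}$ is a past set for $\gh^\circ$. On it, $V$ satisfies a homogeneous linear wave system with principal part given by $\gh^\circ$, so $V=0$ there. Thus $U=U^\circ+V$ agrees with $U^\circ$ to infinite order on $S$. Moreover,
\begin{equation}\label{where}
\mathcal P(U)=0\quad\text{for}\quad 0\le u\le\tfrac85,\quad -u\le x\le1,\quad t\le 3 .
\end{equation}

\smallskip
\emph{Step 3: return to the null gauge.} From the point $(u',1,\theta')$, follow the $\gh$-geodesic with initial velocity $-\partial_x$. Call its parameter $\tau\in[0,\frac54]$ and its velocity $p$. Along it solve
\begin{equation}\label{Y}
Y''=-L(p,p)\,Y,\qquad Y(0)=1,\quad Y'(0)=0,
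\end{equation}
and put $x'=\Theta/Y$. In frame components these equations are smooth in $\lambda$. The angular position satisfies $d\theta/d\tau=\kappa p^\perp$, where $p^\perp$ is the angular part of $p$. Regarding $S^2$ as a subset of $\mathbb R^3$, we therefore have
\begin{equation}\label{xi}
\theta=\theta'+\kappa\xi,\qquad \xi=\int_0^\tau p^\perp\,d\tau ,
\end{equation}
with $\xi$ smooth in $\lambda$. For flat data, $Y=1$, $\xi=0$ and $(u',x',\theta')=(u,x,\theta)$. So for small $\lambda$, $(u',x',\theta')$ are coordinates close to the original ones. The level sets of $u'$ are null.

Now let $\eps\ne0$. Let $\mathcal J$ be the null hypersurface which issues to the future from the sphere $u=x=0$, transversally to $u=0$. It is $C^1$-close to $x=0$. Consider the compact region $\mathcal D$ bounded by $S$, $\mathcal J$ and $\{u'=\frac32\}$. It lies in the set \eqref{where}, and its future boundary is null, so it is a development of its part of $S$. By Theorem~\ref{paetz}, the conformal field equations hold in $\mathcal D$.

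By \eqref{hess}, along any affinely parametrized null geodesic in $\mathcal D$ we have
\begin{equation}\label{Theta}
\Theta''=-L(p,p)\,\Theta .
\end{equation}
On the sphere $u=x=0$, the function $\Theta$ vanishes and its gradient is null, by \eqref{hess}. This gradient is thus tangent to the generators of $\mathcal J$, so $\Theta=\Theta'=0$ initially along them. Hence $\Theta=0$ on $\mathcal J$, and
\[
\mathcal D=\{0\le u'\le\tfrac32,\ 0\le x'\le1\}.
\]

Along the outgoing geodesics, \eqref{Y} and \eqref{Theta} show that the Wronskian $Y'\Theta-Y\Theta'$ is constant, equal to $1$. Therefore $(1/x')'=\Theta^{-2}$, which says that $1/x'$ is an affine parameter for the vacuum metric $g=\Theta^{-2}\gh$. So $(u',1/x',\theta')$ are Gaussian null coordinates for $g$, and $x'^2g=Y^{-2}\gh$ has the form \eqref{metric}. Its Weyl tensor vanishes on $x'=0$.

The new coordinates agree with the old ones to infinite order on $S$, and $Y=1$ there to infinite order. This is because $U=U^\circ$ and $L^\circ(\partial_x,\partial_x)=0$ to infinite order on $S$. The new triple thus has the jets of Step 1, and it continues the given solution smoothly.

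In the scaled frames, the only entries of the differential of the coordinate change which contain $\kappa^{-1}$ are $\kappa^{-1}\partial_{u'}\theta$ and $\kappa^{-1}\partial_{x'}\theta$. By \eqref{xi} these are derivatives of $\xi$. So the new triple is smooth on all of $\Lambda$. Finally, every step commutes with rotations and leaves the flat triple unchanged. $\Box$

\medskip
We now specify the data. By scaling, it suffices to prove Theorem~\ref{main} for $M=2$ and small $a$. We keep the letter $M$ for clarity.

Write the Kerr metric in outgoing Kerr coordinates $(w,\varrho,\theta)$, where $\varrho$ is the Boyer--Lindquist radius. For $a=0$ it is
\[
-(1-2M/\varrho)\,dw^2-2\,dw\,d\varrho+\varrho^2\gamma .
\]
After multiplication by $\varrho^{-2}$, the Kerr metric is smooth in $(a,w,1/\varrho,\theta)$ up to $1/\varrho=0$, where its Weyl tensor vanishes.

Consider the sphere $\{w=0,\varrho=1\}$, which lies inside the white hole. Choose its outgoing null normal smoothly in $a$, equal to $\partial_\varrho$ for $a=0$. Introduce Gaussian null coordinates based on the incoming null hypersurface through this sphere. As in Step 3, the inverse of the affine parameter is smooth up to infinity. We obtain a solution of scale $1$ on an interval $[-\eta,\eta]$, smooth in small $a$, which we call the \emph{Kerr triple}. For $a=0$ it has $\zeta=0$ and
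\begin{equation}\label{schw}
h=r^2\gamma\ \text{ on }u=0,\qquad h=\bigl(1+(M-\tfrac12)u\bigr)^2\gamma\ \text{ on }x=1 .
\end{equation}

\begin{proposition}\label{pulse}
For small $\lambda$ with $\eps\neq0$ there is a solution of scale $1$ on $[-\eta,\eps^2+\frac32]$ with the following properties.
\begin{enumerate}
\item For $u\le0$ it is the Kerr triple.
\item On $A=\{0\le u\le\eps^2\}$, its rescaling \eqref{scaling} extends smoothly to all $\lambda\in\Lambda$. At $\lambda=0$ the rescaling is the flat triple of scale $0$.
\item On $B=\{0\le\ub\le\frac32\}$, where $\ub=u-\eps^2$, the triple itself extends smoothly to all $\lambda\in\Lambda$. At $\lambda=0$ it is flat. At $\lambda=(0,0,m)$ it is a spherically symmetric vacuum solution of Hawking mass $m$.
\end{enumerate}
\end{proposition}

\noindent\emph{Proof.} On $x=1$ we write $h=R^2\sigma$, where $\sigma$ has the area form of $\gamma$. Then \eqref{ray} becomes
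\begin{equation}\label{R}
\partial_u^2R=-\tfrac18|\partial_u\sigma|_\sigma^2\,R .
\end{equation}
The same equation holds with $\ut$ in place of $u$. Let $R_a$, $\sigma_a$ be the values for the Kerr triple. Modify $\sigma_a$ away from $u=0$, by composing with a cutoff of $u$, so that it is defined for all $u$. Note that $\sigma_0\equiv\gamma$.

Choose a smooth field $\Psi_0(\ut,\theta)$ of trace-free $\gamma$-symmetric endomorphisms of $TS^2$, compactly supported in $0<\ut<1$, such that
\begin{equation}\label{iso}
\int_0^1|\partial_{\ut}\Psi_0|^2\,d\ut=2\qquad\text{for every }\theta .
\end{equation}
For example, take two such fields $T_1,T_2$ on $S^2$ without a common zero, normalized so that $|T_1|^2+|T_2|^2=1$. Then take $\Psi_0=\psi_1(\ut)T_1+\psi_2(\ut)T_2$, where the $\psi_i$ have disjoint supports and $\int(\psi_i')^2=2$. Put $\Psi=\sqrt{M-m}\,\Psi_0$ and
\[
\sigma=\sigma_a\bigl(e^{\eps\Psi}\,\cdot\,,\,e^{\eps\Psi}\,\cdot\,\bigr),
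\]
with $\sigma_a$ evaluated at $u=\eps^2\ut$. This has the area form of $\gamma$. Let $R$ solve \eqref{R} with the Kerr initial values at $u=0$, and set $\mathring h=R^2\sigma$.

\smallskip
\emph{The problem $A$.} As a function of $(\lambda,\ut,\theta)$, the tensor $\eps^{-1}\partial_{\ut}\sigma$ is smooth, and it equals $2\partial_{\ut}\Psi$ when $\eps=a=0$. By \eqref{R}, the function $R$ is smooth in these variables, and so is
\begin{equation}\label{dR}
\partial_uR=\partial_uR_a(0)-\frac18\int_0^{\ut}|\eps^{-1}\partial_{\ut}\sigma|_\sigma^2\,R\,d\ut .
\end{equation}
When $\eps=a=0$ we have $R=1$ and $\mathring h=\gamma$. The rescaled Kerr triple is smooth in $\lambda$, and by \eqref{schw} it is flat of scale $0$ when $\eps=a=0$.

So Proposition~\ref{ext} applies in the variable $\ut$, with $\kappa=\eps$. We restrict the resulting triple $(\tilde f,\tilde b,\tilde q)$ to $0\le\ut\le1$ and undo the scaling. This proves the first two assertions. It also shows that $h$ on the cone $\ub=0$ is smooth in $\lambda$, and equals $r^2\gamma$ when $\eps=a=0$.

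\smallskip
\emph{The data behind the pulse.} By \eqref{schw}, \eqref{iso} and \eqref{dR}, at $\ut=1$ and $\eps=a=0$ we have
\[
\partial_uR=M-\tfrac12-\tfrac18\cdot4\cdot2(M-m)=m-\tfrac12 .
\]
For $\ub\ge0$ we have $\sigma=\sigma_a(\eps^2+\ub)$. Hence $\mathring h$ is a smooth function of $(\lambda,\ub,\theta)$ for $0\le\ub\le\frac74$, and
\begin{equation}\label{after}
\mathring h=\bigl(1+(m-\tfrac12)\ub\bigr)^2\gamma\qquad\text{when }\eps=a=0 .
\end{equation}
Integrating \eqref{zetau}, at scale $1$, across the pulse gives
\[
R^2\zeta\big|_{\ub=0}=R^2\zeta\big|_{u=0}-\frac12\int_0^1R^2\bigl(\dv\partial_{\ut}\mathring h-d\,\tr\partial_{\ut}\mathring h\bigr)\,d\ut .
\]
The integral is $\eps$ times a smooth function. So $\zeta$ on the sphere $\{\ub=0,x=1\}$ is smooth in $\lambda$ and vanishes when $\eps=a=0$. By \eqref{zetau}, the same is true of its $u$-derivatives.

All the input of Proposition~\ref{jets}(i) on $\ub=0$ is now known to be smooth in $\lambda$. Therefore the unscaled jets
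\begin{equation}\label{divide}
\partial_u^j(f,b,q)\big|_{\ub=0}=\bigl(\eps^{-2j-2}\partial_{\ut}^j\tilde f,\ \eps^{-2j-1}\partial_{\ut}^j\tilde b,\ \eps^{-2j}\partial_{\ut}^j\tilde q\bigr)\big|_{\ut=1}
\end{equation}
extend smoothly to $\Lambda\times(0,1]\times S^2$. They are rotationally invariant when $\eps=a=0$, and flat when $\lambda=0$.

We must include $x=0$. Each entry on the right of \eqref{divide} has the form $\eps^{-n}Z$, where $Z$ is smooth on $\Lambda\times[0,1]\times S^2$. For each $x>0$ it is bounded as $\eps\to0$. Hence
\[
\partial_\eps^iZ\big|_{\eps=0}=0\qquad(i<n)
\]
for $x>0$, and by continuity also for $x=0$. By Taylor's formula, $\eps^{-n}Z$ is smooth on $\Lambda\times[0,1]\times S^2$.

\smallskip
\emph{The problem $B$.} We have verified the assumptions of Proposition~\ref{ext} in the variable $\ub$, with $\kappa\equiv1$. It provides the solution on $B$. At $\lambda=(0,0,m)$ this is rotationally invariant, and it is vacuum by continuity. Its Hawking mass is therefore constant. We evaluate it at $\ub=0$, $r=1$, where the area radius $R$ satisfies $R=\partial_rR=1$ and, by \eqref{after}, $\partial_uR=m-\frac12$. The result is
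\[
\tfrac12R\,(1+2\,\partial_uR\,\partial_rR)=m .\qquad\Box
\]

\section{Proof of the Theorem}

We need two more known results. The first is the obstruction-free gluing theorem of Mao, Oh and Tao~\cite[Theorem 1.7]{MOT}, with flat inner data. For data $(\bar g,k)$ on the annulus $\mathcal A=\{32<|y|<64\}\subset\mathbb R^3$, they define charges $(\mathbf E,\mathbf P,\mathbf C,\mathbf J)$ by averaging the ADM flux integrals over the radius. These are linear in $(\bar g-\delta,k)$. The last three transform as vectors under rotations, and $\mathbf E$ is the average of
\[
\frac12\int_{|y|=\mathrm{const}}(\partial_i\bar g_{ij}-\partial_j\bar g_{ii})\,\nu^j\,dS .
\]

\begin{quoted}\label{mot}
For each $N\ge2$ there are $e_o,\mu_o,C_o>0$ with the following property. Suppose that vacuum data on $\mathcal A$ satisfy
\[
2|\mathbf P|<\mathbf E<e_o,\qquad |\mathbf C|+|\mathbf J|<\mu_o\mathbf E,\qquad \|(\bar g-\delta,k)\|^2_{H^N\times H^{N-1}}<\mu_o\mathbf E .
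\]
Then they extend to vacuum data on $\{|y|<64\}$ with $\|(\bar g-\delta,k)\|^2_{H^N\times H^{N-1}}<C_o\mathbf E$. The extension is smooth if the given data are.\footnote{The last sentence is the persistence of regularity stated in~\cite[Remark 1.9]{MOT}. We use it only to obtain $C^\infty$ solutions, rather than solutions of arbitrarily high finite differentiability.}
\end{quoted}

The second is Friedrich's theorem~\cite{F}. By the \emph{conformal data} of a hyperboloidal hypersurface we mean the first and second fundamental forms for $\gh$, together with $\Theta$, its normal derivative, $s$, $L$ and $d$, on the closure of the hypersurface.

\begin{quoted}\label{fr}
Let $H_0\cong\mathbb R^3$ be a spacelike hypersurface of Minkowski space which is a standard hyperboloid outside a compact set.\footnote{The case of general $H_0$ reduces to that of the standard hyperboloid by Cauchy stability in a compact region. The choice of conformal factor is immaterial, since a change of it acts smoothly on the data.} Consider smooth hyperboloidal vacuum data whose conformal data are sufficiently close to those of $H_0$ in $C^l$, for a fixed large $l$. Their future development has a compact conformal completion, bounded by the initial hypersurface and the past light cone of a point $i^+$. On it $\gh$ and $\Theta$ are smooth, and there is a function with timelike gradient. The factor $\Theta$ vanishes exactly on the cone, and $d\Theta\neq0$ there except at $i^+$.
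\end{quoted}

Timelike completeness will follow from an elementary observation.

\begin{lemma}\label{complete}
Let $\gh$ and $\Theta$ be smooth near a compact set $\mathcal K$ on which there is a function with timelike gradient. Let $c:[0,\tau_*)\to\mathcal K\cap\{\Theta>0\}$ be an affinely parametrized causal geodesic of $g=\Theta^{-2}\gh$, with $\tau_*<\infty$. Then $c$ has an endpoint in $\{\Theta>0\}$ and extends past it.
\end{lemma}

\noindent\emph{Proof.} Measure vectors with an auxiliary Riemannian metric. The time function is monotone along $c$ and controls $|\dot c|$, so $\int|\dot c|\,d\tau<\infty$. Put $\mu=-g(\dot c,\dot c)$ and $P=\Theta^{-2}\dot c$. The geodesic equation and the chain rule give
\[
\hat\nabla_{\dot c}P=\mu\,\Theta^{-1}\hat\nabla\Theta,\qquad \frac{d}{d\tau}\Theta^{-1}=-P(\Theta).
\]
Thus $Z=|P|+\Theta^{-1}$ satisfies $\dot Z\le C(1+|\dot c|)Z$. By Gronwall's inequality $Z$ is bounded. So $\Theta$ is bounded below and $\dot c$ is bounded. $\Box$

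\medskip
\emph{The hyperboloidal hypersurface.} For $\lambda=0$, the region $B$ is Minkowskian, with time $r+\ub/2$ and radius $|y|=r-\ub/2$. Choose a smooth function $\psi$ on $[\frac43,\infty)$ with $-2\le\psi'<0$ and
\[
\psi=4-2r\ \text{ for }r\le\tfrac74,\qquad \psi=\tfrac14+(2r-\tfrac14)^{-1}\ \text{ for large }r .
\]
The graph $\ub=\psi(r)$ lies in $B$. For $\lambda=0$ it is spacelike, it is a standard hyperboloid far out, and its part $r\le\frac74$ lies in the plane of time $2$. Completing it by the ball $|y|\le\frac23$ in that plane gives a hypersurface $H_0$ as in Theorem~\ref{fr}. For small $\lambda$ the graph remains spacelike up to $x=0$.

On the graph we use the coordinates $y$ of the case $\lambda=0$. The part $\frac43<r<\frac53$ is the annulus $\frac23<|y|<\frac43$, which we dilate to $\mathcal A$. By Proposition~\ref{pulse}, the induced data are smooth in $\lambda$ and equal $(\delta,0)$ at $\lambda=0$.

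At $\lambda=(0,0,m)$ they are rotationally invariant, so $\mathbf P=\mathbf C=\mathbf J=0$. With $\ell=|y|$, write the metric before dilation as
\[
(1+\alpha)\,d\ell^2+(1+\beta)\,\ell^2\gamma ,
\]
where $\alpha$, $\beta$ and $k$ are $O(m)$. The flux integral for $\mathbf E$ equals $4\pi\ell(\alpha-\beta-\ell\beta')$. The Hawking mass equals $\frac12\ell(\alpha-\beta-\ell\beta')+O(m^2)$, and we know that it is $m$. Hence, for general $\lambda$,
\[
(\mathbf E,\mathbf P,\mathbf C,\mathbf J)=(c_0m,0,0,0)+O(m^2+|\eps|+|a|),
\]
with a constant $c_0>0$. Also $\|(\bar g-\delta,k)\|^2_{H^N\times H^{N-1}}=O(|\lambda|^2)$.

Now fix $N$ large compared with $l$, and take
\[
m>0,\qquad \eps=m^2,\qquad |a|\le m^2 .
\]
For small $m$, all the hypotheses of Theorem~\ref{mot} hold. We obtain smooth vacuum data on a hypersurface $H\cong\mathbb R^3$, consisting of the graph and an inner ball. On the ball they are $O(m^{1/2})$-close to the flat data in $H^N\times H^{N-1}$.

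Use a conformal factor equal to $1$ on the ball and to $x$ for large $r$. By Proposition~\ref{pulse} and the Sobolev inequality, the conformal data of $H$ converge in $C^l$ to those of $H_0$ as $m\to0$. We fix $m$ so small that Theorem~\ref{fr} applies, and call the future development $\Gamma$. The constant in Theorem~\ref{main} will be $a_0=m^2/M$.

\medskip
\emph{The Cauchy hypersurface.} A graph $u=\phi(r)$ is spacelike precisely when
\begin{equation}\label{spacelike}
2\phi'+F\phi'^2<0 .
\end{equation}
Let $\Sigma$ coincide with $H$ on the inner ball and for $r\le\frac74$. Continue it by
\[
\ub=4-2r\quad(\tfrac74\le r\le2),\qquad \ut=3-r\quad(2\le r\le3).
\]
These pieces lie in $B$ and in $A$. They are spacelike if $m$ was chosen small enough, because $F$ is small on the first and $\eps^2F=r^2\tilde f$ is small on the second. We have arrived at the sphere $\{u=0,r=3\}$ in Kerr. There $\varrho=3+O(a)$, which lies between the horizon radii $\varrho_-\approx0$ and $\varrho_+\approx4$.

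From this sphere we continue into the Kerr region $u<0$ along a spacelike graph $w=\omega(\varrho,\theta)$. We take $\omega$ independent of $\theta$ for $\varrho\ge\frac72$, and such that the graph is a Boyer--Lindquist slice for large $\varrho$. For $a=0$ this is possible by \eqref{spacelike}, with $F=1-2M/\varrho$. For small $a$ it follows by perturbation on a compact set. The two corners can be rounded off, since the set of gradients of spacelike graphs is convex.

This gives smooth, complete, asymptotically flat vacuum data on $\Sigma\cong\mathbb R^3$. Let $\mathcal M$ be their maximal development. By stationarity, the function $T=w-\omega$ has timelike gradient in Kerr. Along causal curves, $|d\varrho/dT|$ is bounded.

\medskip
\emph{The complete end.} Let $\mathcal N_0$ be the part of Kerr between $\Sigma$ and the cone $u=0$. Let $\mathcal N_1$ be the part of $A\cup B$ between $\Sigma$ and $H$. Form
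\[
\mathcal N=\mathcal N_0\cup\mathcal N_1\cup\Gamma .
\]
This is a smooth vacuum spacetime. Across $u=0$ and $\ub=0$ this follows from Proposition~\ref{pulse}, and across $H$ from local uniqueness for the Cauchy problem. The conformal completions fit together in the same way. They give a smooth null infinity with a regular vertex.

The conformal closure of $\mathcal N_1$ is compact. On it, $u-c_1x$ has timelike gradient for a small $c_1>0$, since the square of this gradient is $-2c_1+c_1^2f$.

Every past inextendible causal curve in $\mathcal N$ reaches $\Sigma$. Indeed, from $\Gamma$ it reaches $H$. In $\mathcal N_1$ it cannot be imprisoned, and it cannot approach $x=0$, which is a null future boundary. So it reaches $\Sigma$ or $u=0$. In $\mathcal N_0$, the bound on $d\varrho/dT$ confines it to a compact set until it reaches $\Sigma$. Thus $\mathcal N$ is a future development of $\Sigma$ and embeds in $\mathcal M$.

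Next let $c$ be a future inextendible causal geodesic in $\mathcal N$. It can pass through $\mathcal N_0$, $\mathcal N_1$, $\Gamma$ only in this order, so it eventually stays in one of them. In the last two cases it is complete by Lemma~\ref{complete}. In the first case $T\to\infty$ along $c$. Since $w$ is bounded above on $\mathcal N_0$, this forces $\varrho\to\infty$. For large $\varrho$, conservation of the Killing energy bounds $dT/d\tau$, so $c$ is again complete.

Every point of $I^+(\Sigma)\subset\mathcal M$ is joined to $\Sigma$ by a timelike geodesic, and by completeness this geodesic stays in $\mathcal N$. Hence
\[
J^+(\Sigma)=\mathcal N .
\]
Every inextendible causal geodesic of $\mathcal M$ meets $\Sigma$. So $\mathcal M$ is future causally geodesically complete.

Every point of $\mathcal N$, and hence of $\mathcal M$, can signal to future null infinity. In $\Gamma$ this holds because the point lies in the chronological past of $i^+$. In $\mathcal N_1$ we follow a curve of constant $(u,\theta)$, which reaches $x=0$ or $H$. In $\mathcal N_0$ we follow an outgoing principal null geodesic, which reaches infinity or $\mathcal N_1$. After reversing time, this proves assertion 1.

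\medskip
\emph{The collapsing end.} Consider the Kerr region $\{T\le0,\ \varrho\ge\frac72\}$. Where $\varrho_-<\varrho\le\varrho_+$, the radius $\varrho$ is nondecreasing along future directed causal curves. Such a curve starting in this region therefore cannot leave it before reaching $T=0$, and it does reach $T=0$ by the bound on $d\varrho/dT$. So the region lies in the past domain of dependence of the Kerr part of $\Sigma$, and embeds in $\mathcal M$.

It contains the complete past null infinity of Kerr and the horizon $\varrho=\varrho_+$. By the same monotonicity, the points of $J^-(\Sigma)$ which can be reached from this null infinity are exactly those of $\{T\le0,\ \varrho>\varrho_+\}$. The coordinate spheres with $\varrho=\frac{15}4$ are past trapped for $a=0$, hence also for small $a$. Reversing time gives assertion 2.

If $a=0$, the past domain of dependence of the Schwarzschild part of $\Sigma$ is bounded by the past directed outward null cone from a sphere inside the white hole. This cone meets the singularity at a finite value of $w$. For all earlier $w$, the domain of dependence extends down to $\varrho=0$. This gives assertion 4.

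For assertion 3, let $\Sigma_{\rm ext}=\Sigma\cap\{\varrho>\varrho_+\}$. Its causal future lies outside the white hole, and contains all points of $\mathcal N_0$ with $\varrho$ large. Every point of null infinity with $u\ge0$, and $i^+$ as well, can be reached from $\Sigma_{\rm ext}$ by a timelike curve to the Kerr part of null infinity followed by a generator. So these points have a neighbourhood in the conformal completion which lies in $I^+(\Sigma_{\rm ext})$. What remains of $\mathcal N$ has compact closure. There is a Cauchy time function having $\Sigma$ as a level set~\cite{BS}, and its sufficiently late level sets miss the white hole. Theorem~\ref{main} is proved. $\Box$

\medskip
The construction produces an infinite-dimensional family of solutions, since $\Psi_0$ is subject only to \eqref{iso}. The solutions are also stable in a sense analogous to that of~\cite{D}. The hypersurfaces $\Sigma$ and $H$ share the ball $|y|<\frac32$, and the hypothesis of Theorem~\ref{fr} is an open condition. Replace the data in a compact subset of this ball by any smooth solution of the constraints which is close enough in $C^{l+2}$. Then Theorem~\ref{fr} still applies and the rest of the construction is unchanged, so all four conclusions persist.

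Some questions are left open. The constant $a_0$ is small and not explicit, so we do not know whether a rapidly rotating Kerr black hole, such as the extremal one of~\cite{Cz}, can have a complete past. Also, the late part of the singularity in assertion 4 is that of Schwarzschild, whose $C^0$-inextendibility was proved in~\cite{Sb}, but we make no claim about the earlier part of the future boundary inside the black hole.

\end{document}
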